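\documentclass[11pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}
\title{Growth of the complexity of polyhedral billiards}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the billiard in any polyhedron of $\R^d$, convex or not, has at most $\exp(Cn^{1-c})$ words of length $n$. Stretched exponential growth does occur for a convex polyhedron of $\R^3$, and for $d\geq4$ its exponent can be arbitrarily close to $1$.
\end{abstract}

\section{Introduction}
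A particle travels in straight lines inside a polyhedron $P\subset\R^d$ and is reflected by the faces like a ray of light. The list of the faces it meets is a word. The number $p(n)$ of words of length $n$ is the complexity of the billiard, and its exponential growth rate is the topological entropy $h_{top}(T)$ of the billiard map $T$. How fast can $p(n)$ grow?

For polygons the entropy is zero \cite{Ka,GKT,GH}. B\'edaride \cite{Be} proved the same for convex polyhedra of $\R^3$, and left higher dimensions open. These results give no rate. The growth is polynomial in special cases such as the hypercube \cite{BH}, and Katok conjectured that it is polynomial in every polygon \cite{Ka2}. Scheglov \cite{Sc} obtained the bound $C\exp(n^\varepsilon)$ for almost every triangle. Krueger, Nogueira and Troubetzkoy \cite{KNT} obtained cubic growth along a subsequence for generic polygons. We know of no earlier explicit subexponential bound valid for all tables, even in the plane.

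Our first theorem removes both hypotheses of \cite{Be} and gives a rate.

\begin{theorem}\label{upper}
Let $d\geq2$ and let $P$ be a polyhedron of $\R^d$, not necessarily convex. There are $C,c>0$ such that, for all $n$,
$$p(n)\leq\exp(Cn^{1-c}).$$
\end{theorem}

\begin{corollary}
In every dimension and for every polyhedron, $h_{top}(T)=0$.
\end{corollary}

One might hope for a polynomial bound. It is false, already for the tables of \cite{Be}.

\begin{theorem}\label{lower}
$(i)$ There are a convex polyhedron of $\R^3$ and $\alpha>0$ such that $p(n)\geq\exp(n^\alpha)$ for infinitely many $n$.

$(ii)$ For every $d\geq4$ and every $\alpha<1$ there is a convex polyhedron of $\R^d$ such that $p(n)\geq\exp(n^\alpha)$ for infinitely many $n$.
\end{theorem}

So Theorem \ref{upper} has the right form for $d\geq3$, and for $d\geq4$ it cannot hold with a $c$ depending only on $d$. The plane is different.

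\begin{theorem}\label{plane}
For every polygon there is $C$ such that $p(n)\leq\exp(C\log^2n)$ for all $n\geq2$.
\end{theorem}

We do not decide whether $\alpha$ can approach $1$ in $\R^3$, and we do not prove Katok's conjecture.

\subsection{Overview of the proofs}
In Pl\"ucker coordinates a word is determined by the signs of $O(n)$ linear forms, see Section 2. In Section 3 we show that distances from these forms to a subspace take few orders of magnitude, with no Diophantine assumption on $P$. It follows that approximate values of $O(n^{1-c})$ of the forms determine all the signs. This proves Theorem \ref{upper} in Section 4.

In Section 5 we show that parallel beams in a convex polyhedron can execute a program with counters. In Section 6 the program performs a binary search on the position of the ray, and each step of the search doubles the number of words. Section 7 treats polygons and is independent of the rest.

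\section{Background and notations}
\subsection{Definitions}
A polyhedron is a finite union of compact convex polytopes of dimension $d$. Its boundary is divided into finitely many faces, which are convex polytopes of dimension $d-1$ with disjoint relative interiors. A \emph{link} is the part of an orbit between two consecutive reflections. A finite orbit is \emph{regular} if it meets $\partial P$ only transversally and avoids the relative boundaries of the faces. We let $p(n)$ be the number of sequences $w_0\dots w_{n-1}$ of faces met consecutively by regular orbits, and $h_{top}(T)=\lim\frac1n\log p(n)$.

The initial conditions giving a word form an open set, and almost every orbit is regular forever. So $p$ is nondecreasing and agrees with the function of \cite{Be}. The letters $C,c$ denote positive constants independent of $n$ and of the word. They may change from line to line.

\subsection{Coding by signs}\label{signs}
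Identify $\R^d$ with the hyperplane $h_0=1$ of $\R^{d+1}$, where $h_0$ is the last coordinate. Choose linear forms $h_1,\dots,h_M$ such that each face is given by one equation $h_j=0$ and some inequalities $h_k\geq0$. Represent the oriented line $x+\R u$ by
$$\omega=(x,1)\wedge(u,0)\in W=\Lambda^2\R^{d+1}.$$
We have $(h_0\wedge h_j)(\omega)=h_j(u,0)$. If this is not zero, the line crosses $h_j=0$ at a point where $h_k$ takes the value
$$(h_k\wedge h_j)(\omega)\,/\,(h_0\wedge h_j)(\omega).$$
Let $\mathcal L$ be the set of nonzero forms $h_j\wedge h_k$, $0\leq j,k\leq M$. Their signs at $\omega$ tell us which faces the line crosses transversally at an interior point, and in which order. Together with the current face, they determine the next face of a regular orbit.

The reflection in the face $i$ acts on $W$ by a linear involution $A_i$. A product of $n$ reflections is an isometry with translation part $O(n)$. Hence
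\begin{equation}\label{norm}
\|B\|,\ \|B^{-1}\|\leq Cn^2\quad\text{for every product $B$ of at most $n$ of the $A_i$.}
\end{equation}

For each word $w_0\dots w_{n-1}$ choose a regular orbit, and let $\omega$ be the line of its first link. List the forms
$$\lambda\circ A_{w_s}\cdots A_{w_1},\qquad \lambda\in\mathcal L,\quad 0\leq s\leq n-2,$$
by increasing $s$, with a fixed order on $\mathcal L$. Call them $f_1,\dots,f_N$, so that $N\leq Cn$. Decomposable bivectors span $W$, so after a perturbation of the orbit no $f_t(\omega)$ is zero. Let $\sigma_t$ be its sign. We have shown:

\begin{lemma}\label{code}
The letter $w_0$ and the signs $\sigma_1,\dots,\sigma_{t-1}$ determine $f_1,\dots,f_t$. The letter $w_0$ and all the signs determine the word.
\end{lemma}

We fix coordinates on $V=W^*$, use the corresponding Euclidean distance, and put $D=\dim V$.

\subsection{Related results}
Buzzi \cite{Bu} proved that piecewise isometries have zero entropy, and Kruglikov and Rypdal \cite{KR} bounded the entropy of piecewise affine maps by their expansion rates. Section \ref{signs} brings the billiard close to their setting. Their proofs, like ours, use an induction on dimension, but they give no rate.

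The idea of computing with reflected rays is due to Moore \cite{Mo} and to Reif, Tygar and Yoshida \cite{RTY}; see also \cite{MR}. Their simulations of universal machines use curved mirrors. We use only the flat faces of a convex polyhedron. We need one result from complexity theory, and only for Theorem \ref{lower}$(i)$.

\begin{theorem}[\cite{CDL,HAB}]\label{logspace}
The sum and the product of a list of integers, and the integer quotient of two integers, all written in binary, can be computed with logarithmic work space.
\end{theorem}

\section{Scales}
Fix $n\geq2$ and a word of length $n$. The \emph{scale} of $y>0$ is $\lfloor\log y/\log n\rfloor$. We write $y\asymp y'$ if $n^{-C}y\leq y'\leq n^Cy$. Multiplying a set of numbers by a common factor, or replacing each of them by an equivalent one, multiplies the number of their scales by at most a constant.

\subsection{Values of polynomials}
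Let $\xi\in\R^k$ be the list of all entries of the matrices $A_i$ and of the forms of $\mathcal L$. Let $\mathcal R_\ell$ be the set of finite nonzero numbers $|Q_1(\xi)/Q_2(\xi)|$, where $Q_1,Q_2$ are integer polynomials of degree at most $\ell$ with coefficients of modulus at most $2^\ell$. Put $K=4k+2$.

\begin{lemma}\label{poly}
The set $\mathcal R_\ell$ meets at most $C\ell^K$ of the intervals $[2^j,2^{j+1})$.
\end{lemma}
\begin{proof}
These polynomials lie in a space of dimension at most $\nu=(\ell+1)^k$. By Cramer's rule, any $\nu+1$ of them satisfy a nontrivial linear relation with integer coefficients bounded by $H=\nu!\,2^{\ell\nu}$. So there are no $\nu+1$ nonzero values $|Q(\xi)|$ each more than $\nu H$ times the next: the first term of the relation with a nonzero coefficient would dominate the others.

Starting from the largest value, we can therefore cover the nonzero values by $\nu$ intervals $[y/(\nu H),y]$. These meet $O(\nu\log(\nu H))=O(\ell^{2k+1})$ dyadic intervals. Taking quotients squares this bound.
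\end{proof}

\begin{corollary}\label{local}
Let $J$ be an interval of at most $\ell$ indices, let $t\in J$, and let $Y,Y'$ be subspaces spanned by forms $f_s$ with $s\in J$. If the ratio $\dist(f_t,Y)/\dist(f_t,Y')$ is finite and nonzero, then its square is $\asymp$ to an element of $\mathcal R_{C\ell}$.
\end{corollary}
\begin{proof}
For $s\in J$ we can write $f_s=\tilde f_s\circ B$, where $B$ does not depend on $s$ and $\tilde f_s$ involves at most $\ell$ reflections. By \eqref{norm}, removing $B$ changes distances by a factor $\asymp1$. A squared distance to a subspace is a quotient of two Gram determinants. For the forms $\tilde f_s$ these are integer polynomials in $\xi$, of degree at most $C\ell$ and with coefficients at most $2^{C\ell}$.
\end{proof}

\subsection{Distances to a subspace}
The next lemma replaces an arbitrary subspace by subspaces to which Corollary \ref{local} applies.

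\begin{lemma}\label{flag}
Let $F\subset V$ be finite and let $Z$ be a subspace of dimension $q$. There are subspaces $Y_0,\dots,Y_q$ spanned by elements of $F$, with $\dim Y_i\leq i$, and numbers $\delta_0,\dots,\delta_q\geq0$, with $\delta_q=1$, such that every $f\in F$ satisfies, for some $i$,
$$2^{-q-2}\,\delta_i\dist(f,Y_i)\leq\dist(f,Z)\leq2^{q+2}\,\delta_i\dist(f,Y_i).$$
\end{lemma}
\begin{proof}
We construct subspaces $Y_i\subset Z_i$ with $\dim Z_i=q$, starting from $Y_0=0$ and $Z_0=Z$. Let $i<q$. If $F\subset Y_i$, put $\delta_i=0$ and keep both subspaces.

Otherwise let $\delta_i$ be the minimum of $\dist(f,Z_i)/\dist(f,Y_i)$ over $F\setminus Y_i$, attained at $f^*$. In $Y_i^\perp$, the projection of $f^*$ makes an angle of sine $\delta_i$ with the nonzero subspace $Z_i\cap Y_i^\perp$. So there is a rotation $R$ fixing $Y_i$ pointwise, with $\|R-I\|\leq2\delta_i$ and $f^*\in RZ_i$. Put $Z_{i+1}=RZ_i$ and $Y_{i+1}=Y_i+\R f^*$.

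In both cases every $f\in F$ satisfies
$$\delta_i\dist(f,Y_i)\leq\dist(f,Z_i),\qquad|\dist(f,Z_{i+1})-\dist(f,Z_i)|\leq2\delta_i\dist(f,Y_i).$$
So either $\dist(f,Z_i)\leq4\delta_i\dist(f,Y_i)$, or $\dist(f,Z_{i+1})$ is within a factor $2$ of $\dist(f,Z_i)$. Take the first $i$ for which the first alternative holds. If there is none, then $Y_i$ grew at every step, so $Y_q=Z_q$ and we take $i=q$.
\end{proof}

\begin{lemma}\label{ratio}
There is $c_0>0$ with the following property. For all subspaces $Z,Z'$ and every interval $I$ of $m$ indices, the finite nonzero ratios $\dist(f_t,Z)/\dist(f_t,Z')$, $t\in I$, have at most $Cm^{1-c_0}$ different scales.
\end{lemma}
\begin{proof}
Let $R_s(m)$ be the largest number of scales when $\dim Z+\dim Z'\leq s$ and $I$ has at most $m$ indices. Clearly $R_0(m)\leq1$.

Let $\ell\leq m$, and cut $I$ into at most $2m/\ell$ intervals $J$ of at most $\ell$ indices. For each $J$ apply Lemma \ref{flag} to $F=\{f_t:t\in J\}$, once with $Z$ and once with $Z'$. Each of our ratios is then $\asymp$ to a number
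$$\frac{\delta_i}{\delta'_j}\cdot\frac{\dist(f_t,Y_i)}{\dist(f_t,Y'_j)}.$$

$\bullet$ If $i=\dim Z$ and $j=\dim Z'$, the first factor is $1$. By Corollary \ref{local} and Lemma \ref{poly}, these ratios have at most $C\ell^K$ scales for all the intervals $J$ together.

$\bullet$ Otherwise $\dim Y_i+\dim Y'_j\leq s-1$, and the first factor depends only on $J,i,j$. These ratios have at most $CR_{s-1}(\ell)$ scales for each $J$.

Thus $R_s(m)\leq C\ell^K+C(m/\ell)R_{s-1}(\ell)$. With $\ell=\lceil m^{1/(K+1)}\rceil$, induction gives $R_s(m)\leq Cm^{1-(K+1)^{-s}}$. Take $s=2D$.
\end{proof}

\subsection{Key point}
\begin{proposition}\label{key}
Let $\omega\in W$ be any vector at which no $f_t$ vanishes. There is a set $S$ of at most $Cn^{1-c}$ indices such that every $f_t$ is a sum of at most $D$ terms $b_sf_s$ with
$$s\in S,\qquad s\leq t,\qquad|b_sf_s(\omega)|\leq n^C|f_t(\omega)|.$$
\end{proposition}
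\begin{proof}
We may assume $|\omega|=1$. Let $Z$ be the hyperplane of forms vanishing at $\omega$, and put $g_t=f_t/|f_t(\omega)|=f_t/\dist(f_t,Z)$. We prove the following statement by induction on $j$.

\emph{Let $Y$ be a subspace of codimension $j$ and $I$ an interval of $m$ indices. There is $S\subset I$ with $|S|\leq Cm^{1-c_0^j}$ such that, modulo $Y$, each $g_t$ with $t\in I$ is a sum of at most $j$ terms $a_sg_s$ with $s\in S$, $s\leq t$ and $|a_s|\leq n^C$.}

The proposition is the case $Y=0$. For $j=0$ take $S=\emptyset$. For $j>0$ put $y_t=\dist(g_t,Y)$. Let $t_1<\dots<t_r$ be the indices of $I$ at which $y_t$ is positive and has a larger scale than all earlier positive values in $I$. Lemma \ref{ratio} gives $r\leq Cm^{1-c_0}$. Before $t_1$ we have $g_t\in Y$. The points $t_i$ cut the rest of $I$ into intervals $I_i$ starting at $t_i$, and $y_t\leq ny_{t_i}$ on $I_i$.

Apply the induction hypothesis to $I_i$ and $Y+\R g_{t_i}$. We get a set $S_i\subset I_i$ and, for $t\in I_i$, a relation
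$$g_t\equiv ag_{t_i}+\sum a_sg_s\pmod Y.$$
Taking distances to $Y$ gives $|a|y_{t_i}\leq y_t+\sum|a_s|y_s\leq n^Cy_{t_i}$, so $|a|\leq n^C$. Let $S$ consist of the $t_i$ and the elements of the $S_i$. With $c'=c_0^{j-1}$, concavity gives
$$|S|\leq r+C\sum_i|I_i|^{1-c'}\leq r+Cr^{c'}m^{1-c'}\leq Cm^{1-c_0c'}.\qedhere$$
\end{proof}

\section{Proof of Theorem \ref{upper}}
For each word, the set $\{\omega\in W:\sigma_tf_t(\omega)\geq1\text{ for all }t\}$ is nonempty. Choose $\omega$ in one of its minimal faces; it need not represent a line. The forms with $|f_t(\omega)|=1$ then span the same space as all the $f_t$. Expressing each $f_t$ in a basis made of such forms, Cramer's rule gives $|f_t(\omega)|\in\mathcal R_{Cn}$. By Lemma \ref{poly} these values lie in a list of $n^C$ dyadic intervals which does not depend on the word.

Let $S$ be given by Proposition \ref{key}, and let $C_1$ be the exponent in its last inequality. Put $\eta=n^{-C_1}/(2D)$, and divide each dyadic interval of the list into $\lceil1/\eta\rceil$ equal parts. Attach to the word the following data: the letter $w_0$, the set $S$, and for each $s\in S$ the sign $\sigma_s$ and the part containing $|f_s(\omega)|$. The number of possible data is at most $\exp(Cn^{1-c}\log n)$.

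Suppose that two words, with vectors $\omega$ and $\omega'$, have the same data. Assume that their signs agree before the index $t$. By Lemma \ref{code} they have the same forms $f_1,\dots,f_t$. For $s\in S$ with $s\leq t$ we then have $|f_s(\omega')-f_s(\omega)|\leq\eta|f_s(\omega)|$. Writing $f_t=\sum b_sf_s$ as in Proposition \ref{key}, we get
$$|f_t(\omega')-f_t(\omega)|\leq\eta\sum|b_sf_s(\omega)|\leq\tfrac12|f_t(\omega)|.$$
So the signs agree at $t$ too. By induction all the signs agree, and the two words are equal. Decreasing $c$ absorbs the factor $\log n$. \qed

\begin{remark}
For a convex polyhedron, $c$ depends only on $d$ and the number of faces. The proof uses only \eqref{norm} and Lemma \ref{code}, so the same bound holds for every piecewise isometry with finitely many polyhedral pieces.
\end{remark}

\section{Circuits}
\subsection{Definitions}
Let $E=\R^{d-1}$, with orthonormal basis $e_1,\dots,e_{d-1}$. It will be the cross-section of a beam of parallel rays.

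\begin{definition}
A \emph{circuit} is a finite directed graph with two kinds of nodes. A \emph{split} has one entry and two exits marked $\pm$. A \emph{merge} has two entries marked $\pm$ and one exit. Some entries and exits may be unused. Each node carries a nonconstant affine function on $E$, its \emph{test}. Each arc carries an orientation preserving isometry of $E$.

A \emph{run} is a finite path with a point of $E$ at each node, consecutive points being related by the isometry of the arc. At each node the test must be nonzero, and its sign must be the mark of the exit taken (at a split) or of the entry used (at a merge).

A family of runs is \emph{diverging} if they start at the same node and no path is an initial segment of another. We let $\mathcal N(n)$ be the largest size of a diverging family of runs with at most $n$ arcs and with all points in the ball $|z|<3$.
\end{definition}

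Reversing the arcs, inverting the isometries and exchanging splits with merges gives a circuit which undoes the given one. Any Boolean combination of tests can serve as a split. Indeed, go through the complete decision tree, gather the leaves with answer yes through a reversed copy of the tree, and gather the others through a second copy. Reversing this gives the corresponding merge.

The initial points of the runs along a given path form an open set. So we may ignore the finitely many hyperplanes on which such auxiliary tests vanish.

\subsection{Circuits inside a convex polyhedron}
\begin{proposition}\label{realize}
Let $d\geq3$. For every circuit there are a convex polyhedron of $\R^d$ and a constant $C$ such that $p(Cn)\geq\mathcal N(n)$ for all $n$.
\end{proposition}
\begin{proof}
Join each unused entry or exit to its twin in a reversed copy of the circuit, so that all are used. Change coordinates at each node so that its test is a positive multiple of $z_1$. The runs we have to realize still stay in a fixed ball.

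$\bullet$ \emph{Mirrors.} Subdivide each arc into a chain of edges. Place the vertices of the resulting graph, nodes included, in an open cap of the unit sphere of $\R^d$ in which all scalar products are positive. For an edge $e=vv'$ and a small $\rho>0$ put
$$\nu_e=-\frac{v+v'}{|v+v'|},\qquad H_e=\rho\nu_e.$$
We will choose the vertices distinct and the $\nu_e$ distinct. The central ray of the edge goes from $v$ to $H_e$ and then to $v'$. At $H_e$ place the hyperplane producing this reflection. At $v$ place one such hyperplane for each pair of an incoming and an outgoing edge. There are two at a node and one at any other vertex.

As $\rho\to0$, the outer normals tend to $\nu_e$ at $H_e$ and to $v$ at $v$. For $v'\neq v$ and $e'\neq e$ we have
$$\langle v,v'-v\rangle<0,\qquad\langle v,H_e-v\rangle<0,\qquad\langle\nu_e,v\rangle<0,\qquad\langle\nu_e,\nu_{e'}-\nu_e\rangle<0.$$
So for small $\rho$ each reflection point lies strictly on the inner side of every mirror placed at another point. Let $P$ be the intersection of the inner half-spaces with a large cube. Every mirror carries a face of $P$, and the central rays run through the interior of $P$.

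$\bullet$ \emph{Nodes.} Let $v$ be a split. Let $u$ be the direction of the incoming ray, $e_\pm$ the outgoing edges, and $n_\pm$ the normals of the two mirrors. A ray $v+z+\R u$, with $z\perp u$ small, meets the mirror $+$ first exactly when
$$\psi(z)=\frac{\langle n_+,z\rangle}{\langle n_+,u\rangle}-\frac{\langle n_-,z\rangle}{\langle n_-,u\rangle}>0.$$
After the reflection it moves away from the other mirror, because $H_{e_+}$ is strictly on the inner side of that mirror. The same holds with the signs exchanged.

The normal $n_\pm$ is proportional to $u-u_\pm$, where $u_\pm$ is the outgoing direction. Expanding in $\rho$ shows that $\psi/\rho$ tends to $\frac12\langle\nu_{e_-}-\nu_{e_+},\cdot\rangle$. This form is nonzero on $v^\perp$, since the $\nu_{e_\pm}$ are distinct points of the open hemisphere opposite to $v$. We identify $u^\perp$ isometrically with $E$ so that $\psi$ is a positive multiple of $z_1$. We do this continuously in $\rho\geq0$, respecting the orientation of the sphere at $\rho=0$. A merge is a split with time reversed. These identifications depend only on the nodes and their neighbours, which we fix first, in general position. The other vertices are called free.

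$\bullet$ \emph{Linear parts.} Following parallel rays along a chain gives a linear isometry of $E$. At $\rho=0$ the reflection at $v$ is the identity of $v^\perp$, and the reflection at $H_e$ is the parallel transport along the geodesic $vv'$ of the sphere. So the limiting isometry is the parallel transport along the geodesic polygon of the chain.

Transport around a geodesic triangle rotates the tangent plane of the triangle by its area and fixes the orthogonal complement. Small rotations of this kind generate $SO(d-1)$. By inserting small triangles we can thus give each chain the linear part prescribed by its arc. Call \emph{block} a succession of small triangles, one in each coordinate plane. The transport around a block is a submersion to $SO(d-1)$ as a function of its vertices. We include $d+5$ blocks in each chain.

Some vertices now have equal positions, but we regard them as independent variables. Near this configuration, consider the manifold of positions of the free vertices which give all the prescribed linear parts. Its projection to any $d+4$ free vertices is open, since an untouched block in each chain compensates for their motion. So a generic point of it has distinct vertices and distinct $\nu_e$, and the vertices of each chain span $\R^d$. By the implicit function theorem, for small $\rho>0$ a nearby configuration has exactly the prescribed linear parts. Fix it.

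$\bullet$ \emph{Translation parts.} Shifting the mirror at $H_e$ parallel to itself translates the outgoing beam. At $\rho=0$ this translation is a nonzero multiple of the tangent to the edge $e$. Transported to the end of the chain, these tangents span $E$. Indeed, a vector orthogonal to all of them is constant in $\R^d$ under the transport, hence orthogonal to all the vertices, hence zero. They still span $E$ for small $\rho$. So shifts of size $O(\varepsilon)$ make the chain of an arc with isometry $g$ act by $z\mapsto\varepsilon g(z/\varepsilon)$.

For $\varepsilon$ small, every run in our fixed ball, multiplied by $\varepsilon$, is now followed by a billiard orbit with at most $C$ reflections per arc. Diverging runs meet different faces. Extending their words to length $Cn$ proves the proposition.
\end{proof}

\subsection{Variable parameters}
Until the end of Section 5, $d$ is $3$ or $4$. We first allow the circuit to depend on $n$, and then remove this dependence by a Baire argument, in the spirit of \cite{KZ}.

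\begin{definition}
A \emph{scheme} is a circuit with variables. Each test has a fixed linear part and a variable constant term. Each arc carries a composition of fixed linear rotations, variable translations and, if $d=4$, rotations by variable angles about the axis $\R e_1$.

A scheme has \emph{exponent} $\alpha>0$ if the following holds for infinitely many $n$: there are values of the variables, with the angles as small as we wish, giving a diverging family of at least $\exp(n^\alpha)$ runs with at most $n$ arcs.
\end{definition}

\begin{proposition}\label{baire}
If a scheme has exponent $\alpha$ and $0<\alpha'<\alpha$, then some circuit satisfies $\mathcal N(n)\geq\exp(n^{\alpha'})$ for infinitely many $n$.
\end{proposition}
\begin{proof}
$\bullet$ \emph{Loops.} Let $u,e$ be orthonormal vectors, let $\kappa>0$, and put
$$\Omega=\{z:\kappa|\langle z,u\rangle|<\langle z,e\rangle\}.$$
For $\theta\in(0,1)$ we use two maps $F_\theta$.

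The first acts on the slab $|\langle z,u\rangle|<\frac12$ by adding $\theta$ to $\langle z,u\rangle$ modulo $1$. It is realized by a split at $\langle z,u\rangle=\frac12-\theta$, two translations, and a merge at $\langle z,u\rangle=\theta-\frac12$. The second is the rotation by $2\pi\theta$, parallel to the plane of $u$ and $e$, which fixes $-e$.

A \emph{loop} computes the first return of $F_\theta$ to $\Omega$. It consists of a merge on the condition $z\in\Omega$, then $F_\theta$, then a split on $z\in\Omega$ whose negative exit goes back to the merge.

Let $q$ be an odd prime, $0<a<q$ and $\theta=(a+\beta)/q$. For $\beta=0$ and $0<j<q$, the point $F_\theta^j(0)$ lies outside $\overline\Omega$, and this orbit avoids the discontinuity. Suppose now that $z$ and $\beta$ are small in terms of $q$, and that $z$ and $F_\theta^q(z)$ lie in $\Omega$. Then the loop makes exactly $q$ turns. It translates $z$ by $\beta u$ in the first case, and rotates it by $2\pi\beta$ about $-e$ in the second.

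$\bullet$ \emph{Simulation.} Represent a point $z$ of the scheme by $z+\delta e_2$, where $\delta$ is small in terms of $q$ and $|z|$ is small compared with $\delta$.

The sign of $z_1$ is read directly. A translation along $e_1$ is a loop of the first kind with $u=e_1$ and $e=e_2$.

For a fixed rotation $g$ with $ge_2\neq\pm e_2$, apply $g$ and then translate by $\delta(e_2-ge_2)$. This translation is a loop of the first kind, with $u$ along $e_2-ge_2$, with $e$ along $e_2+ge_2$, and with $\kappa$ so small that $e_2,ge_2\in\Omega$. Every rotation is a product of two such $g$. By conjugation and composition we get all translations and all tests.

Finally let $R$ be a rotation about $\R e_1$ by an angle small compared with $\delta$. A loop of the second kind with $u=e_3$ and $e=e_2$ replaces $z$ by $Rz+(1+\delta)(Re_2-e_2)$. A translation removes the last term.

Replacing every test and operation of the scheme in this way gives a circuit $\mathcal C_\theta$. It depends only on a vector $\theta\in(0,1)^L$, with one coordinate for each loop.

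$\bullet$ \emph{Baire argument.} Let $U_{n_0}$ be the set of $\theta$ such that $\mathcal C_\theta$ has $\mathcal N(n)\geq\exp(n^{\alpha'})$ for some $n\geq n_0$. It is open, because runs are defined by strict inequalities.

To see that it is dense, take an open set. It contains a point of $q^{-1}\mathbb Z^L$ for some large prime $q$. Choose $\delta$ small in terms of $q$ and of the open set. Then choose $n$ large, and values of the variables as in the definition of the exponent, with angles small compared with $\delta$. Multiplying all translations and constant terms by a small factor makes the runs small compared with $\delta$. These choices give a vector $\theta$ in the open set for which $\mathcal N(Cqn)\geq\exp(n^\alpha)$. As $q$ was fixed before $n$, this is at least $\exp((Cqn)^{\alpha'})$ when $n$ is large.

So $U_{n_0}$ is dense, and any $\theta\in\bigcap U_{n_0}$ proves the proposition.
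\end{proof}

\subsection{Counters}
A \emph{machine} is built like a scheme, but it acts on counters $c_1,\dots,c_k\in\{0,\dots,m\}$ and on a point $x\in E$. Its tests are ``$c_j=0$'' and the sign of $x_1$. Its operations add $\pm1$ to a counter, or apply to $x$ one of the operations allowed in a scheme.

\begin{lemma}\label{counters}
Every machine is simulated by a scheme which does not depend on $m$. Each step takes $O(m)$ arcs, provided that $x$ stays small enough in terms of $m$.
\end{lemma}
\begin{proof}
Put $b=1/(4m+1)$ and store the state as
$$z=x+\sum_jc_jb^je_1.$$
Changes of counters and translations of $x$ are translations of $z$. Variable rotations fix $e_1$, so they act on $x$ alone.

The other steps use a \emph{transfer}. For fixed independent vectors $u,u'$, it turns $x+\sum c_jb^ju$ into $x+\sum c_jb^{k+1-j}u'$. Let $\phi,\phi'$ be linear forms dual to $u,u'$, and assume $|\phi(x)|,|\phi'(x)|<b^k/4$. The transfer has stages $j=1,\dots,k$.

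Stage $j$ begins with a merge, entered from outside when $\phi'(z)<b^{k+1-j}/2$. A split follows, and the stage ends if $\phi(z)<b^j/2$. Otherwise we translate by $b^{k+1-j}u'-b^ju$ and return to the merge. Since $m\sum_{i\geq1}b^i=\frac14$, after $i$ turns we have
$$|\phi(z)-(c_j-i)b^j|<b^j/2,\qquad|\phi'(z)-ib^{k+1-j}|<b^{k+1-j}/2.$$
So all the merges are legal, and the stage makes exactly $c_j$ turns.

To test $c_j=0$, run $j-1$ stages of the transfer from $e_1$ to $e_2$, compare $\phi(z)$ with $b^j/2$, and undo the stages on both exits. To test $x_1$, do the same with the whole transfer, after which $z_1=x_1$. Merges are obtained by reversal.

To apply a fixed rotation $g$ to $x$, choose $u'$ parallel to neither $e_1$ nor $ge_1$. Apply $g$ to $z$, transfer from $ge_1$ to $u'$, and undo the transfer from $e_1$ to $u'$.
\end{proof}

Machines are reversible, while ordinary algorithms are not. The next lemma bridges the gap with the tree traversal of Lange, McKenzie and Tapp \cite{LMT}.

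\begin{lemma}\label{tour}
Let $G_0,G_1,\dots$ be words in a finite set of operations on $x$. Suppose that a Turing machine prints $G_a$ using work space $O(\log(a+2))$. Then there is a machine which, for all $m\geq2$ and $0\leq a<m$, applies $G_a$ to $x$ in at most $m^C$ steps and restores its counters. Initially one counter holds $a$, and each of the others holds a prescribed one of the values $0,m$.
\end{lemma}
\begin{proof}
A work tape of $O(\log m)$ bits can be stored in a bounded number of integers of $[0,m]$. So $G_a$ is printed by a deterministic finite automaton with one head on $[0,a]$ and a bounded number of heads on $[0,m]$. At each step it sees which heads are at an end, moves at most one head by one unit, and prints at most one letter. We represent each head by two counters with constant sum.

We can arrange that no transition enters the initial state or leaves the final state. We can also arrange that just one transition leaves the former and just one enters the latter. These two move no head, and apply only when all heads are at $0$.

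Consider the graph whose vertices are the configurations and whose edges are the steps. Each vertex has at most one outgoing edge, and the computation halts. So the component of the initial configuration is a tree with at most $m^C$ vertices. The initial and final configurations are leaves, and no other vertex of the tree has their states.

Each edge at a vertex has one of finitely many types, given by the transition used and its direction. The set $\tau$ of types present is determined by the state and by which counters equal $0$ or $1$, and this can be tested. Order the types cyclically. Start at the initial leaf, and always leave a vertex by the edge following the one by which we arrived. Apply the letter of an edge when crossing it forwards, and its inverse when crossing it backwards.

This walk reaches the final leaf after crossing each edge at most twice. The excursions cancel, so the total operation is $G_a$.

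It remains to see that the walk is performed by a machine. Use one arc for each state, type of edge and direction of crossing. On arrival by the type $i$, a decision tree finds $\tau$. Connect its leaf $(i,\tau)$ to the leaf $(i',\tau)$ of a reversed tree leading to the departure arc of type $i'$, where $i'$ follows $i$ in $\tau$. Since $i\mapsto i'$ is a permutation of $\tau$, no entry is used twice.
\end{proof}

\subsection{Small translations}
\begin{lemma}\label{small}
Let $d=3$ and $r=1$, or let $d=4$ and $r\geq1$. There is a machine with the following property. For every $m\geq2$ its variables can be chosen, with arbitrarily small angles and translations, so that it maps $x$ to $x+\tau_se_1$ whenever $r$ of its counters hold the digits $a_1,\dots,a_r<m$ of $s=\sum a_im^{i-1}$. Here
$$0<\tau_{s+1}\leq\tau_s/2.$$
The machine restores its counters and takes at most $C_rm^{C}$ steps, where $C$ does not depend on $r$.
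\end{lemma}
\begin{proof}
Let $\gamma>0$ be arbitrarily small.

$\bullet$ \emph{Case $d=3$.} Identify $E$ with $\mathbb C$ and $e_1$ with $1$. Let $\lambda$ be a complex number of modulus one with $\lambda+\lambda^{-1}=\frac12$. In the ring of Laurent polynomials in $X$, put $Y=X+X^{-1}$. Then
$$Y^a-2^{-a}=(2Y-1)U,\qquad U=\sum_{j=0}^{a-1}2^{-j-1}Y^{a-1-j}.$$
Let $\lfloor U\rfloor$ be obtained by taking the integer part of each coefficient of $U$ in the variable $X$, and put
$$Q_a=Y^a-(2Y-1)\lfloor U\rfloor=2^{-a}+(2Y-1)(U-\lfloor U\rfloor).$$
The first expression shows that $Q_a=\sum_{|j|\leq a}q_jX^j$ has integer coefficients. The second shows that $|q_j|\leq5$ and $Q_a(\lambda)=2^{-a}$.

Let $R$ be the multiplication by $\lambda$ and $\Gamma$ the translation by $\gamma$. The word $G_a=\prod_jR^j\Gamma^{q_j}R^{-j}$ is the translation by $2^{-a}\gamma$. The $q_j$ are obtained from binomial coefficients by additions and divisions by powers of $2$. Logarithmic space is closed under composition, so by Theorem \ref{logspace} the word $G_a$ can be printed in space $O(\log(a+2))$. Lemma \ref{tour} gives the machine.

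$\bullet$ \emph{Case $d=4$.} We use iterated commutators, as in the Solovay--Kitaev algorithm \cite{DN}. Let $X_jz=e_j\times z$, so that $X_1X_2-X_2X_1=X_3$. Let $\pi$ be the rotation $e_1\mapsto e_2\mapsto e_3\mapsto e_1$. For rotations $g,h$ put
$$g*h=\pi\,[g,\pi h\pi^{-1}]\,\pi^{-1},\qquad\text{where }[g,h]=ghg^{-1}h^{-1}.$$
Say that a rotation depending on $\epsilon$ has \emph{order} $i\geq1$ if it equals $I+\epsilon^i(X_1+o(1))$ as $\epsilon\to0$. The identity $[g,h]-I=(gh-hg)g^{-1}h^{-1}$ shows that orders add under $*$.

Let $G_a$ be the $*$-product of $a+1$ copies of one variable rotation, bracketed by repeated halving. It is printed by a recursion of depth $O(\log(a+2))$ with four calls at each level. The size of the current factor can be recomputed from $a$ and the list of calls. So Lemma \ref{tour} applies.

Take $r$ copies of the resulting machine. The $i$-th copy reads $a_i$ and uses the angle $\epsilon^{m^{i-1}}$. By concatenating these machines, their reverses and $\pi^{\pm1}$, form the $*$-product $g_s$ of their $r$ outputs. It has order $s+s_0$, where $s_0=\sum m^{i-1}$.

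The commutator of $g_s$ with the translation by $\gamma e_2$ is the translation by
$$\gamma(g_s-I)e_2=\gamma\epsilon^{s+s_0}(e_3+o(1)).$$
Compose it with its conjugate by the half-turn about $e_3$, and conjugate the result by $\pi$. We get a translation exactly along $e_1$, of length $\tau_s=2\gamma\epsilon^{s+s_0}(1+o(1))$. For fixed $m$, every small enough $\epsilon$ gives $0<\tau_{s+1}\leq\tau_s/2$. The number of copies of the basic machine depends only on $r$.
\end{proof}

\section{Proof of Theorem \ref{lower}}
Take $d$ and $r$ as in Lemma \ref{small}, and put $\bar s=m^r-1-s$. We build a machine which goes through $s=0,1,\dots,m^r-1$.

Store each digit of $s$ as a pair of counters $(a_i,m-1-a_i)$. The second components are the digits of $\bar s$. Use $r$ nested cycles, the outermost one for $a_r$. The cycle for $a_i$ consists of a merge on $a_i=0$, its body, and a split on $m-1-a_i=0$. If this last condition fails, we increase $a_i$ by one and return to the merge. At the exit, the reversed cycle with empty body resets $a_i$ to $0$.

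The innermost body does three things.
\begin{enumerate}
\item It splits on the sign $\sigma$ of $x_1$.
\item On the branch $\sigma$ it translates $x$ by $-\sigma\tau_se_1+\sigma\tau_{\bar s}e_2$.
\item It merges the two branches on the sign of $x_2$.
\end{enumerate}
These are available by Lemma \ref{small}, reversal, and conjugation by a quarter-turn.

Choose any signs $\sigma_0,\dots,\sigma_{m^r-1}$ and start from $x=\sum_s\sigma_s\tau_se_1$. By induction, at the split of step $s$ and at the merge of step $s$ we have respectively
$$x_1=\sum_{t\geq s}\sigma_t\tau_t\qquad\text{and}\qquad x_2=\sum_{t\leq s}\sigma_t\tau_{\bar t}.$$
In both sums the term $t=s$ is larger than all the others together. So the run takes the branch $\sigma_s$, and the merge is legal. We obtain $2^{m^r}$ diverging runs.

Taking $\gamma$ small keeps $x$ as small as Lemma \ref{counters} requires. In the corresponding scheme the runs have at most $C_rm^{r+C}$ arcs, with $C$ independent of $r$. The scheme therefore has every exponent $\alpha<r/(r+C)$. By Propositions \ref{baire} and \ref{realize}, for each such $\alpha$ there is a convex polyhedron of $\R^d$ with $p(n)\geq\exp(n^\alpha)$ for infinitely many $n$.

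With $d=3$ and $r=1$ this is $(i)$. With $d=4$ and $r$ large it is $(ii)$ in $\R^4$. For $d>4$, extend the circuit trivially from $\R^3$ to $\R^{d-1}$ before applying Proposition \ref{realize}. \qed

\section{Proof of Theorem \ref{plane}}
Triangulate the polygon so that each side is a union of edges. Consider orbits avoiding the vertices, and code a link by the sequence of edges it meets, its two ends included. Let $\bar p(n)$ be the number of codes of $n$ consecutive links. It is nondecreasing, and $p(n)\leq\bar p(n)$.

In the unfolding, a code is realized by the oriented lines which leave certain vertices strictly on their left and certain others strictly on their right. So its set of initial directions is a finite intersection of open half-circles, that is, an open arc.

The number of codes with a given initial direction is polynomial, as shown by Gutkin and Troubetzkoy \cite{GT}. We recall the argument. The linear reflections in the sides generate a group with a finitely generated abelian subgroup of index two. So at most $Cn^A$ directions can be reached from the given one within $n$ links, for some $A$. Along an edge of the boundary, the code changes only at points whose orbit hits a vertex within $n$ links. Each such point lies on a backward orbit of at most $n$ links issued from a vertex in one of these directions. Hence there are at most $Cn^{A+1}$ codes with the given initial direction. By time reversal, the same bound holds for a given final direction.

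A code of $2n$ links is a pair $(w',w'')$ of codes of $n$ links. Attach to $w'$ its arc of directions after the last reflection, and to $w''$ its arc of initial directions. These two arcs meet. When two open arcs meet, one of them contains all the points just after the starting point of the other. For a given arc of either family, at most $Cn^{A+1}$ arcs of the other family do this. Therefore
$$\bar p(2n)\leq Cn^{A+1}\,\bar p(n).$$
Iterating gives $\log\bar p(2^j)\leq Cj^2$ for $j\geq1$, and the theorem follows by monotonicity. \qed

\end{document}
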